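\documentclass{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{thmx}{}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gb}{\overline{G}}

\title{A Finite $p$-Group Isomorphic to Its Automorphism Group is Trivial or Dihedral of Order Eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dihedral group of order $8$ is isomorphic to its own automorphism group, and an old problem (Problem 15.29 of the Kourovka Notebook) asks whether any other non-trivial finite $p$-group has this property.  We prove that none does.  More generally, if a non-trivial finite nilpotent group reappears at any later stage of its automorphism tower, then it is dihedral of order $8$.  The first step is of independent interest: the automorphism group of a non-abelian finite $p$-group always has $p$-rank at least that of the group.  The corresponding statement for orders is known to be false.  The proofs rest on a Schreier inequality for derivations and on an analysis of its case of equality.
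\end{abstract}

\section{Introduction}
\label{intro}

In this paper we find all finite $p$-groups that are isomorphic to their own automorphism group, or to any of their iterated automorphism groups.  All groups and modules are finite.

Helleloid and Martin~\cite{hm} proved that, in several asymptotic senses, the automorphism group of a $p$-group is almost always a $p$-group.  (For the typical $p$-group of a given order, see the recent work of Su and Xia~\cite{sx} and of Li and Qiao~\cite{lq}.)  So the operation $G \mapsto \Aut(G)$ usually takes $p$-groups to $p$-groups, and one would like to know its fixed points.  Two are familiar: the trivial group and the dihedral group $D_8$ of order $8$.  Whether there are others is an old problem, recorded by Mann~\cite[Question 10]{man} and in the Kourovka Notebook~\cite[Problem 15.29]{kou}.  The closest earlier work is that of Cutolo~\cite{cut}.  He showed that there are no further examples among groups of class $2$, powerful groups, groups with center of prime order, groups with an abelian subgroup of index $p$, groups of coclass at most $3$, and some other families.

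It is tempting to argue that $\Aut(G)$ is simply too large.  Gasch\"utz~\cite{gas} proved that a non-abelian $p$-group has a non-inner automorphism of $p$-power order, and K{\i}zmaz~\cite{kiz} has recently proved Berkovich's conjecture that one of order $p$ exists.  But a comparison of orders alone cannot succeed.  Gonz\'alez-S\'anchez and Jaikin-Zapirain~\cite{gj} constructed non-abelian $p$-groups with $|\Aut(G)| < |G|$, and Gan, Omirov and Ruan~\cite{gor} constructed $p$-groups with $|\Aut(G)| = |G|$ for every $p \ge 7$.

Write $\Aut^0(G) = G$ and $\Aut^{n+1}(G) = \Aut(\Aut^n(G))$.  These groups form the \emph{automorphism tower} of $G$.  Our main theorem solves the problem and also excludes cycles of every length.

\begin{thm} \label{mainthm}
Let $G$ be a finite nilpotent group, and suppose that $\Aut^n(G) \cong G$ for some $n \ge 1$.  Then $G$ is trivial or $G \cong D_8$.  In particular, $D_8$ is the only non-trivial finite $p$-group isomorphic to its automorphism group.
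\end{thm}

There are three steps in the proof.  They occupy Sections~\ref{ranksec}, \ref{tightsec}, and~\ref{ordersec}, and we describe them now.

The first step replaces the order by an invariant that behaves better.  Fix a prime $p$.  For any group $X$, let $m(X)$ be its \emph{$p$-rank}, the largest dimension of an elementary abelian $p$-subgroup.

\begin{thm} \label{rankthm}
If $G$ is a non-abelian $p$-group, then $m(\Aut(G)) \ge m(G)$.
\end{thm}

Call $G$ \emph{tight} if it is a non-abelian $p$-group and $m(\Aut(G)) = m(G)$.  Once abelian groups have been dealt with, Theorem~\ref{rankthm} shows that every group in a cycle of non-trivial $p$-groups is tight.  The second step describes tight groups.  Let $\E(G)$ be the set of elementary abelian subgroups of $G$ of order $p^{m(G)}$.  Call a member of $\E(G)$ \emph{exceptional} if it is normal in $G$ and equal to its own centralizer.  The \emph{core} of a subgroup is the intersection of its conjugates.

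\begin{thm} \label{tightthm}
If $G$ is tight, then at least one of the following holds.
\begin{enumerate}
\item[(1)] $G$ has an elementary abelian normal subgroup with cyclic quotient.
\item[(2)] Some member of $\E(G)$ is exceptional.
\item[(3)] All members of $\E(G)$ have the same core $A$.  If $C = C_G(A)$ and $R = [C,G]C^pA$, then $|C:R| = p$ and there are exactly $|A|$ derivations from $G/R$ to $A$.
\end{enumerate}
\end{thm}

The third step shows that the order becomes useful again when the rank stays constant twice in a row.  Let $r(G) = m(Z(G))$.  We say that a $p$-group $G$ \emph{grows} if either $|\Aut(G)| > |G|$, or $|\Aut(G)| = |G|$ and $r(\Aut(G)) > r(G)$.

\begin{thm} \label{orderthm}
Suppose that $G$ and $\Aut(G)$ are both tight $p$-groups.  Then $G$ grows or $G \cong D_8$.
\end{thm}

Section~\ref{dersec} collects the facts about derivations used in all three steps.  Building automorphisms from derivations is a method that goes back to Gasch\"utz~\cite{gas} and Schmid~\cite{sch}, and it is also used in~\cite{kiz}.  The main point here is to combine these automorphisms with the inner automorphisms induced by a subgroup that need not be normal (Lemma~\ref{liftlem}).  We do not use the results of~\cite{cut} or~\cite{kiz}.  Theorem~\ref{mainthm} is deduced in Section~\ref{summarysec}.

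\section{Derivations}
\label{dersec}

This section recalls the link between derivations and automorphisms, bounds the number of derivations from below, and gives a criterion for a group to grow.

\subsection{Preliminaries}

Let $G$ be a $p$-group.  We write $d(G)$ for its minimal number of generators, $\Phi(G)$ for its Frattini subgroup, and $G'$ for its derived subgroup.  Throughout,
\[
S = \Omega_1(Z(G))
\]
is the subgroup of central elements of order dividing $p$, so $\dim S = r(G)$.  Let $\iota(x)$ be the inner automorphism $g \mapsto xgx^{-1}$.  For $\alpha \in \Aut(G)$ we have $\alpha\iota(x)\alpha^{-1} = \iota(\alpha(x))$, and so
\begin{equation} \label{commute}
\textrm{$\alpha$ commutes with $\iota(x)$ if and only if $\alpha(x)x^{-1} \in Z(G)$.}
\end{equation}

If $M$ is an $\F_pP$-module, then $M^P$ is its space of fixed points, and $\Der(P,M)$ is the space of \emph{derivations}, the maps $\delta : P \to M$ with $\delta(gh) = \delta(g) + g\delta(h)$.  We set
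\[
\chi(P,M) = \dim \Der(P,M) - \dim M = \dim H^1(P,M) - \dim H^0(P,M).
\]

An elementary abelian normal subgroup $A$ of $G$ is an $\F_pG$-module under conjugation, and we write it additively when convenient.  If $S \le A$, then $A^G = S$.  Given a normal subgroup $R$ of $G$ with $A \le R \le C_G(A)$, let $Y(R,A)$ be the group of automorphisms of $G$ that act trivially on $R$ and on $G/A$.  Its elements are the maps
\[
\alpha_\delta : g \mapsto \delta(g)g, \qquad \delta \in \Der(G/R,A),
\]
and $\delta \mapsto \alpha_\delta$ is an isomorphism (see~\cite[Result 1.1]{sch}).  Thus $Y(R,A)$ is elementary abelian, it contains $\iota(A)$, and
\begin{equation} \label{yorder}
|Y(R,A)| = |A| \, p^{\chi(G/R,A)}.
\end{equation}

\begin{lem} \label{centlem}
If $x \in C_G(A)$ and $[x,G] \le R$, then $\delta(x) \in A^G$ for all $\delta \in \Der(G/R,A)$, and $\iota(x)$ centralizes $Y(R,A)$.
\end{lem}

\begin{proof}
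For $g \in G$ we have $\delta(x) + \delta(g) = \delta(xg) = \delta(gx) = \delta(g) + g\delta(x)$.  This proves the first claim, and the second follows from~(\ref{commute}).
\end{proof}

We will use the following standard facts.  The first is in Brown~\cite[Theorem VI.8.5]{bro}, and the next two are in Huppert~\cite[III.7.5, III.7.6 and III.11.9]{hup}.  The last holds because $[g^2,h] = [g,h]^2 = 1$ in such a group.

\begin{prop} \label{facts}
Let $P$ be a $p$-group.
\begin{enumerate}
\item[(a)] An $\F_pP$-module $M$ is free if and only if $H^1(P,M) = 0$.
\item[(b)] If $P$ is non-cyclic and has no normal subgroup isomorphic to $\Z_p \times \Z_p$, then $P$ is a non-abelian $2$-group of maximal class, so $|Z(P)| = 2$.
\item[(c)] If $P$ is a non-abelian $2$-group with $|P:P'| = 4$, then $P$ has maximal class, so $|Z(P)| = 2$.
\item[(d)] If $|P'| = 2$, then $\Phi(P) \le Z(P)$.
\end{enumerate}
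\end{prop}

\subsection{A Schreier Inequality}

For the trivial module, the next lemma is Schreier's bound on the number of generators of a subgroup.  Its proof is the usual argument for partial Euler characteristics of pro-$p$ groups (compare Koch~\cite[Chapter 5]{koc}).  We include it because we need the case of equality.

\begin{lem} \label{schreier}
Let $H$ be a subgroup of a $p$-group $P$, and let $M$ be an $\F_pP$-module.  Then
\[
\chi(H,M) \le |P:H| \, \chi(P,M).
\]
If equality holds, then the restriction map $H^2(P,M) \to H^2(H,M)$ is injective.
\end{lem}

\begin{proof}
Let $n = |P:H|$.  The module of functions $P/H \to \F_p$ has a composition series with trivial factors that begins with the constant functions.  Tensoring with $M$ gives modules
\[
M = M_1 \subseteq M_2 \subseteq \cdots \subseteq M_n
\]
with $M_i/M_{i-1} \cong M$, where $M_n$ is coinduced from the $H$-module $M$.  By Shapiro's Lemma, $H^j(P,M_n) \cong H^j(H,M)$ for all $j$, and the map induced by $M_1 \subseteq M_n$ is restriction.  In particular $\chi(P,M_n) = \chi(H,M)$.

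For $2 \le i \le n$ there is an exact sequence
\begin{multline*}
0 \to \Der(P,M_{i-1}) \to \Der(P,M_i) \to \Der(P,M) \\
\to H^2(P,M_{i-1}) \to H^2(P,M_i).
\end{multline*}
Hence $\chi(P,M_i) \le \chi(P,M_{i-1}) + \chi(P,M)$, with equality exactly when the last map is injective.  Both claims follow by summing over $i$.
\end{proof}

\begin{cor} \label{kercor}
Let $P$ be a $p$-group, let $M$ be a non-zero $\F_pP$-module, and let $K$ be the kernel of the action.
\begin{enumerate}
\item[(a)] We have $|P:K| \, \chi(P,M) \ge (d(K)-1)\dim M$.  In particular, $\chi(P,M) \ge 0$ if $K \neq 1$, and $\chi(P,M) \ge 1$ if $K$ is non-cyclic.
\end{enumerate}
Now suppose that $K \neq 1$ and $\chi(P,M) \le 0$.  Then $\chi(P,M) = 0$, the group $K$ is cyclic, and the following hold.
\begin{enumerate}
\item[(b)] The restriction map $H^2(P,M) \to H^2(K,M)$ is injective.
\item[(c)] If $U \le P$ is elementary abelian and $U \cap K = 1$, then $M$ is a free $\F_pU$-module.
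\item[(d)] If $P$ is non-cyclic, then $M^P \le [M,P]$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $\Der(K,M) = \Hom(K,M)$, we have $\chi(K,M) = (d(K)-1)\dim M$.  Everything up to and including (b) now follows from Lemma~\ref{schreier}.

For (c), let $K_0$ be the subgroup of order $p$ in $K$.  It is central in $P$, and $\Der(K_0 \times U, M) \cong M^U \oplus \Der(U,M)$.  Hence
\[
\dim H^1(U,M) = \chi(K_0 \times U, M) \le 0
\]
by Lemma~\ref{schreier}, and Proposition~\ref{facts}(a) applies.

If (d) fails, then $M = \F_p \oplus M'$ for some submodule $M'$.  As $K$ acts trivially on $M'$, part (a) gives $\chi(P,M) = d(P) - 1 + \chi(P,M') \ge 1$, a contradiction.
\end{proof}

\subsection{Counting Automorphisms}
\label{countsec}

Let $A$ be an elementary abelian normal subgroup of a $p$-group $G$ with $S \le A$, and put $\Gb = G/A$.  Let $B$ be the group of automorphisms of $G$ that normalize $A$ and act trivially on both $\Gb$ and $S$.  Let $\Gamma$ be the group that $B$ induces on $A$.  The kernel of $B \to \Gamma$ is $Y(A,A)$, so
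\begin{equation} \label{border}
|B| = |A| \, p^{\chi(\Gb,A)} \, |\Gamma|.
\end{equation}
By elementary extension theory (see Wells~\cite{wel}), $\Gamma$ consists of the module automorphisms of $A$ that fix $S$ pointwise and fix the class of the extension $G$ in $H^2(\Gb,A)$.

\begin{lem} \label{growlem}
With this notation, suppose that $\Gb$ is non-cyclic and that one of the following holds:
\begin{enumerate}
\item[(a)] $p^{\chi(\Gb,A)} \, |\Gamma| \ge |Z(\Gb)|$;
\item[(b)] $p^{\chi(\Gb,A)} \ge |Z(\Gb) \cap (C_G(A)/A)|$.
\end{enumerate}
Then $G$ grows.
\end{lem}

\begin{proof}
We have $\iota(x) \in B$ exactly when $xA \in Z(\Gb)$.  So there is a homomorphism $Z(\Gb) \to \Gamma$ with kernel $Z(\Gb) \cap (C_G(A)/A)$, and (b) implies (a).  By~(\ref{border}) and (a),
\[
|B \, \Inn(G)| = |B| \, |\Gb : Z(\Gb)| \ge |G|.
\]
Thus $|\Aut(G)| \ge |G|$.  If equality holds, then $\Aut(G) = B \, \Inn(G)$, so every automorphism acts trivially on $S$ and on $\Gb/\Phi(\Gb)$.  The automorphisms $\alpha_\lambda$ with $\lambda \in \Hom(\Gb,S)$ are then central in $\Aut(G)$.  Therefore $r(\Aut(G)) \ge d(\Gb) \, r(G) > r(G)$.
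\end{proof}

\section{The Rank Does Not Decrease}
\label{ranksec}

Here we prove Theorem~\ref{rankthm}.  Let $G$ be a non-abelian $p$-group.  To each $E \in \E(G)$ we attach three normal subgroups of $G$:
\[
A = \textrm{the core of $E$}, \qquad C = C_G(A), \qquad L = [E,G]A.
\]
The maximality of $E$ gives $S \le A$, so $A \neq 1$.  Since $C$ is normal and contains $E$, we have $L \le C$.

Passing from $E$ to $\iota(E)$ loses the subgroup $S$.  The next lemma makes up for this loss with derivations into the core.

\begin{lem} \label{liftlem}
Let $R$ be a normal subgroup of $G$ with $L \le R \le C$.  Then $\iota(E) \, Y(R,A)$ is an elementary abelian subgroup of $\Aut(G)$ of order $|E| \, p^{\chi(G/R,A)}$.
\end{lem}

\begin{proof}
Both factors are elementary abelian, and they commute by Lemma~\ref{centlem}.  If $x \in E$ and $\iota(x) \in Y(R,A)$, then $[x,G] \le A$.  So $A\langle x \rangle$ is a normal subgroup of $G$ lying in $E$, and $x \in A$.  Conversely, $\iota(A) \le Y(R,A)$.  Hence the product has order $|E:A| \, |Y(R,A)|$, and~(\ref{yorder}) finishes the proof.
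\end{proof}

\begin{lem} \label{properlem}
If $E$ is not exceptional, then $L \neq C$.
\end{lem}

\begin{proof}
Suppose that $L = C$.  The normal closure $W$ of $E$ then satisfies $W \le C \le [W,G]A$.  Since $G$ is nilpotent, $W = A$.  Thus $E = A = L = C$.
\end{proof}

For exceptional subgroups we use the case of equality in Lemma~\ref{schreier}.

\begin{lem} \label{hyperlem}
Let $A_0 < A$ be elementary abelian normal subgroups of $G$ with $|A:A_0| = p$ and $S \le A_0$.  Then $\chi(G/A_0,A_0) \ge 1$.
\end{lem}

\begin{proof}
We have $\chi(A/A_0,A_0) = 0$.  If the claim fails, then equality holds in Lemma~\ref{schreier}, so $H^2(G/A_0,A_0) \to H^2(A/A_0,A_0)$ is injective.  Since $A$ splits over $A_0$, so does $G$.  Let $H$ be a complement to $A_0$ in $G$.  Then $H \cap A$ has order $p$ and is normalized by $H$ and by $A_0$.  It is therefore central in $G$, and so lies in $S \le A_0$.  This is absurd.
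\end{proof}

\begin{thmx}[Theorem~\ref{rankthm}]
If $G$ is a non-abelian $p$-group, then $m(\Aut(G)) \ge m(G)$.
\end{thmx}

\begin{proof}
Choose $E \in \E(G)$.  If $E$ is not exceptional, then $\chi(G/L,A) \ge 0$ by Lemma~\ref{properlem} and Corollary~\ref{kercor}(a).  Lemma~\ref{liftlem} with $R = L$ then gives the result.

If $E$ is exceptional, then $E = A = C \neq G$, so $A \neq S$.  Choose a normal subgroup $A_0$ of $G$ with $S \le A_0 < A$ and $|A:A_0| = p$.  By Lemma~\ref{hyperlem} and~(\ref{yorder}), $|Y(A_0,A_0)| \ge |E|$.
\end{proof}

\section{Groups Whose Rank Does Not Increase}
\label{tightsec}

In this section we prove Theorem~\ref{tightthm}.  We keep the notation $A$, $C$, $L$ of Section~\ref{ranksec}, and from now on we put
\[
R = [C,G]C^pA.
\]
Note that $L\Phi(C) \le R \le \Phi(G)A$.  In particular, $G/R$ is cyclic only if $G/A$ is cyclic.

\begin{lem} \label{tightlem}
Suppose that $G$ is tight and that $E \in \E(G)$ is not exceptional.  Then $|C:R| = p$ and $\chi(G/R,A) = 0$.  Moreover:
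\begin{enumerate}
\item[(a)] if $E$ is normal, then $C/A$ is cyclic and non-trivial, $C$ is abelian, and $\chi(G/A,A) = 0$;
\item[(b)] if $E$ is not normal, then $C/A$ is non-cyclic and $E \not\le R$.
\end{enumerate}
\end{lem}

\begin{proof}
By tightness and Lemma~\ref{liftlem}, both $\chi(G/L,A)$ and $\chi(G/R,A)$ are at most $0$.  By Lemma~\ref{properlem} and Corollary~\ref{kercor}, the group $C/L$ is cyclic and non-trivial, and $\chi(G/L,A) = 0$.  Since $C \neq A$ and $G$ is a $p$-group, $R \neq C$.  As $C/R$ is an elementary abelian quotient of $C/L$, it has order $p$.  Corollary~\ref{kercor} now gives $\chi(G/R,A) = 0$.

If $E$ is normal, then $L = A$.  Since $A$ is central in $C$, part (a) follows.

Suppose that $E$ is not normal.  Then $C/A$ is non-cyclic, since otherwise $E/A$ would be characteristic in $C/A$.  Let $V = C/\Phi(C)A$, a module of dimension at least $2$, and let $W$ be the submodule generated by the image of $E$.  Because $R/L$ has index $p$ in the cyclic group $C/L$, we have $R = \Phi(C)L$.  So the image of $R$ in $V$ lies in $[W,G]$.  If $E \le R$, then $W \le [W,G]$, whence $W = 0$.  But then $|V| = |C:R| = p$, a contradiction.
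\end{proof}

By Lemma~\ref{tightlem}, all of Corollary~\ref{kercor} applies to the action of $G/R$ on $A$.  The next two lemmas use this to compare $E$ with the other members of $\E(G)$.

\begin{lem} \label{corebound}
Suppose that $G$ is tight, that $E \in \E(G)$ is not exceptional, and that $G/A$ is non-cyclic.  Then the core of every member of $\E(G)$ has dimension at least $d(G) \, r(G)$.
\end{lem}

\begin{proof}
By Corollary~\ref{kercor}(d), $S \le [A,G] \le \Phi(G)$.  Thus $Y(S,S) \cong \Hom(G,S)$ has dimension $d(G) \, r(G)$.  It centralizes $\Inn(G)$ by~(\ref{commute}).

Let $E_1 \in \E(G)$ have core $A_1$.  If $x \in E_1$ and $\iota(x) \in Y(S,S)$, then $S\langle x \rangle$ is normal in $G$, so $x \in A_1$.  Hence the elementary abelian group $\iota(E_1) \, Y(S,S)$ has dimension at least
\[
m(G) - \dim A_1 + d(G) \, r(G).
\]
By tightness, this is at most $m(G)$.
\end{proof}

The following proof begins with the usual comparison of orders from the theory of the Thompson subgroup.

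\begin{lem} \label{containlem}
Under the hypotheses of Lemma~\ref{corebound}, every member of $\E(G)$ contains $A$.
\end{lem}

\begin{proof}
Let $E_1 \in \E(G)$.  By the maximality of $E_1$, it suffices to show that $E_1 \le C$.  Suppose not, and write $E_1 = (E_1 \cap C) \times U$ with $U \neq 1$.  The group $(E_1 \cap C)A$ is elementary abelian, so its order is at most $|E_1|$.  Hence
\[
|U| \ge |A : A \cap E_1| \ge |A : A^U|.
\]
By Corollary~\ref{kercor}(c), applied to the image of $U$ in $G/R$, the module $A$ is free over $\F_pU$, say of rank $k$.  So $|U| \ge p^{k(|U|-1)}$.  This forces $p = 2$, $|U| = 2$, and $\dim A = 2$.

Write $U = \langle t \rangle$.  Since $A$ is not central, $r(G) = 1$ and $|G:C| = 2$.  Lemma~\ref{corebound} gives $d(G) = 2$.  As $G/R$ is non-cyclic of order $4$, we get
\[
A \le R = \Phi(G).
\]

If $E$ is not normal, then Lemma~\ref{tightlem}(b) provides an involution $e \in C \setminus R$.  Then $G = \langle e,t \rangle$ is dihedral, so $\Phi(G)$ is cyclic and cannot contain $A$.

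If $E$ is normal, then $m(G) = 2$, and $E_1 = S\langle t \rangle$ is normal by Lemma~\ref{corebound}.  So $t$ is central modulo $S$.  Since $G$ is generated by $t$ and one other element, $G' = S$.  By Proposition~\ref{facts}(d), $A \le \Phi(G) \le Z(G)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tightthm}]
Suppose that (1) and (2) fail.  Then Lemma~\ref{containlem} applies to every $E \in \E(G)$.  So the core of each member lies in every other member, and all the cores are equal.  The rest of (3) is contained in Lemma~\ref{tightlem}.
\end{proof}

\section{From the Rank to the Order}
\label{ordersec}

We now prove Theorem~\ref{orderthm}, taking the three cases of Theorem~\ref{tightthm} in turn.  Throughout this section, $G$ and $G^* = \Aut(G)$ are tight $p$-groups.

\subsection{Cyclic Quotients}

\begin{prop} \label{cyclicprop}
If $G$ has an elementary abelian normal subgroup with cyclic quotient, then $|G^*| > |G|$ or $G \cong D_8$.
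\end{prop}

\begin{proof}
Let $A$ be such a subgroup.  Replacing $A$ by $AS$, we may assume that $S \le A$.  Write $G = A\langle x \rangle$ with $|G:A| = p^n$, and let $w = x^{p^n}$, so that $w \in S$.  Put $r = r(G)$.  As a module,
\[
A \cong \bigoplus_{i=1}^r \F_p[T]/(T-1)^{\ell_i},
\]
where $x$ acts as $T$.  Since $G$ is non-abelian, some $\ell_i$ is at least $2$.

Let $k$ be a positive integer prime to $p$.  On each summand, take the ring automorphism $T \mapsto T^k$ and multiply it by the scalar that makes it act as $k$ on the line of fixed points.  This gives a linear bijection $\theta$ of $A$ with $\theta(xv) = x^k\theta(v)$ and $\theta(w) = kw$.  So $\theta$ extends to an automorphism of $G$ with $x \mapsto x^k$.  Thus every automorphism of $G/A$ lifts to $G$.  Since $G^*$ is a $p$-group, $p = 2$.

Use the notation of Subsection~\ref{countsec}.  A derivation from $G/A$ to $A$ may send $x$ to any element killed by $(T-1)^{2^n-1}$.  So $\chi(G/A,A) = -t$, where $t$ is the number of $i$ with $\ell_i = 2^n$.  If $\varphi$ is a module endomorphism of $A$ that kills $S$, then $1+\varphi$ is bijective, because its kernel has no non-zero fixed point.  It extends to an automorphism of $G$ fixing $x$.  Hence $|\Gamma| = 2^\gamma$, where
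\[
\gamma = \dim \Hom_G(A/S,A) = \sum_{i,j} \min(\ell_i-1,\ell_j).
\]
By~(\ref{border}),
\[
|G^*| \ge |\Aut(G/A)| \, |B| = 2^{\gamma-t-1} |G|.
\]

We may therefore assume that $\gamma - t \le 1$.  An index $i$ with $\ell_i = 1$ contributes nothing to $\gamma - t$.  An index with $\ell_i \ge 2$ contributes at least $\ell_i + r - 3$, and at least $\ell_i + r - 2$ if $\ell_i \neq 2^n$.  So every $\ell_i$ is at most $2$, and three cases remain.

\medskip
\noindent\emph{Case 1: $\dim A = 2$ and $n = 1$.}  Then $G$ is non-abelian of order $8$ and contains a four-group, so $G \cong D_8$.

\medskip
\noindent\emph{Case 2: $\dim A = 2$ and $n \ge 2$.}  The element $x^{2^{n-1}}$ is central and lies outside $S$, so it is not an involution.  Thus $\langle x \rangle$ has order $2^{n+1} \ge 8$ and index $2$ in $G$.  It follows that $m(G) = 2$ and $S \le \Phi(G)$.  The automorphism that fixes $A$ pointwise and inverts $x$ is an involution.  It centralizes the four-group $Y(S,S)$ and does not lie in it.  So $m(G^*) \ge 3$, contradicting tightness.

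\medskip
\noindent\emph{Case 3: $\dim A = 3$, $r = 2$, and $n = 1$.}  Then $|G| = 16$, $m(G) = 3$, and $G/S$ is a four-group.  So $Y(S,S)$ has dimension $4$, again contradicting tightness.
\end{proof}

\subsection{Exceptional Subgroups}

\begin{prop} \label{exceptprop}
If $A \in \E(G)$ is exceptional and $G/A$ is non-cyclic, then $G$ grows.
\end{prop}

\begin{proof}
If $\chi(G/A,A) \ge 0$, apply Lemma~\ref{growlem}(b).  Otherwise, Lemma~\ref{schreier} with $H = 1$ shows that $a = \dim A$ satisfies $a \ge |G:A| \ge 4$.

Choose $A_0$ as in Lemma~\ref{hyperlem}, and let $C_0 = C_G(A_0)$.  By that lemma, tightness, and~(\ref{yorder}), we have $\chi(G/A_0,A_0) = 1$.  Suppose that $C_0 \neq A$.  Then $C_0$ is non-abelian, so $C_0/A_0$ is non-cyclic.  Corollary~\ref{kercor}(a) gives
\[
a - 1 \le |G:C_0| \le |G:A|/2 \le a/2,
\]
which is false.  So $C_0 = A$, and Lemma~\ref{growlem}(b) applies to $A_0$.
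\end{proof}

\subsection{A Common Core}

In this subsection we assume that (1) and (2) of Theorem~\ref{tightthm} fail for $G$.  Fix $E \in \E(G)$, and let $A$, $C$, and $R$ be as in Section~\ref{tightsec}.  By Theorem~\ref{tightthm}, these three subgroups are characteristic, and $\Gb = G/A$ is non-cyclic.  Put
\[
a = \dim A, \qquad r = r(G), \qquad Y = Y(R,A), \qquad E^* = \iota(E) \, Y.
\]
Then $Y$ is a normal subgroup of $G^*$ of dimension $a$, and $E^* \in \E(G^*)$ by Lemma~\ref{liftlem}.

\begin{defn}
An element $z \in G$ is \emph{admissible} if $z \notin C$ and $z^p \in R$.
\end{defn}

If $z$ is admissible, then $A$ is a free $\F_p\langle zR \rangle$-module by Corollary~\ref{kercor}(c).  The key observation is that this freeness is lost on passing from $A$ to $Y$, which conflicts with the tightness of $G^*$.

\begin{lem} \label{freelem}
Let $z$ be admissible.
\begin{enumerate}
\item[(a)] If $[A,z] \not\le S$, then either $E^*$ is exceptional in $G^*$ or its core properly contains $Y$.
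\item[(b)] If $[A,z] \le S$, then $p = 2$, $[A,z] = S$, $a = 2r$, $d(G) = 2$, and $R \le \Phi(G)$.  Furthermore, $\Inn(G)$ centralizes $Y$, and $G/C$ is elementary abelian.
\end{enumerate}
\end{lem}

\begin{proof}
By freeness, $\dim [A,z] = a - a/p$ and $S \le C_A(z) \le [A,z]$.

(a) Suppose that $E^*$ is not exceptional and has core $Y$.  Let $C^* = C_{G^*}(Y)$ and $R^* = [C^*,G^*](C^*)^pY$.  By Lemma~\ref{centlem}, $\iota(C) \le C^*$.  Since also $\iota(A) \le Y$, we get $\iota(R) \le R^*$, and so $\iota(z)^p \in R^*$.  On the other hand $\iota(z) \notin C^*$, since $[A,z] \not\le S$ means that $\iota(z)$ does not centralize $\iota(A)$.  By Lemma~\ref{tightlem} for $G^*$ and Corollary~\ref{kercor}(c), $Y$ is a free $\F_p\langle \iota(z)R^* \rangle$-module.  Hence
\[
\dim C_Y(\iota(z)) = a/p.
\]

We compute this dimension in a second way.  Since $H^1(\langle zR \rangle,A) = 0$, every $\delta \in \Der(G/R,A)$ has $\delta(z) \in [A,z]$.  By~(\ref{commute}), $C_Y(\iota(z))$ is the kernel of the linear map
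\[
Y \to [A,z]/S, \qquad \alpha_\delta \mapsto \delta(z) + S.
\]
So its dimension is at least $a - (a - a/p - r) = a/p + r$, a contradiction.

(b) Here $S = C_A(z) = [A,z]$, so $r = a/p = a - a/p$.  Thus $p = 2$ and $a = 2r$.  Lemma~\ref{corebound} gives $d(G) = 2$, and $R \le \Phi(G)$ because $G/R$ is non-cyclic.  Now $\Hom(G/R,S)$ has dimension $2r = a$, so it is all of $\Der(G/R,A)$.  By~(\ref{commute}), $\Inn(G)$ centralizes $Y$.  Looking at principal derivations shows that $[A,G] \le S$.  So $G/C$ embeds in $\Hom(A/S,S)$ and is elementary abelian.
\end{proof}

\begin{prop} \label{normalprop}
If $E$ is normal in $G$, then $G$ grows.
\end{prop}

\begin{proof}
Here $E = A$ and $E^* = Y$.  By Lemma~\ref{tightlem}(a), $C = A\langle c \rangle$ is abelian, $K = C/A$ is non-trivial, and $\chi(\Gb,A) = 0$.  Comparing orders shows that $Y = Y(A,A)$.  Also $A \neq S$, since $C \neq G$.

We first claim that
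\begin{equation} \label{gammaclaim}
1 + \varphi \in \Gamma \quad \textrm{for every $\varphi \in \Hom_G(A/S,S)$,}
\end{equation}
with $\Gamma$ as in Subsection~\ref{countsec}.  Let $\eta \in H^2(\Gb,A)$ be the class of the extension $G$.  Under the isomorphism $H^2(K,A) \cong A$ given by the generator $cA$, the restriction of $\eta$ corresponds to $c^{|K|}$.  This element has order dividing $p$ and lies in the cyclic normal subgroup $C^p = \langle c^p \rangle$, so it lies in $S$.  Hence $1+\varphi$ fixes the restriction of $\eta$.  By Corollary~\ref{kercor}(b), it fixes $\eta$.  This proves~(\ref{gammaclaim}).  In particular, $\Gamma \neq 1$.

If $\Gb$ has no normal subgroup isomorphic to $\Z_p \times \Z_p$, then $|Z(\Gb)| = 2$ by Proposition~\ref{facts}(b), and $G$ grows by Lemma~\ref{growlem}(a).  We finish by showing that no such subgroup $N$ exists.

Suppose that it does.  Let $K_0$ be the subgroup of order $p$ in $K$, which is central in $\Gb$.  We may assume that $K_0 \le N$; otherwise replace $N$ by the product of $K_0$ and a subgroup of order $p$ in $N \cap Z(\Gb)$.  Write $N = K_0 \times \langle zA \rangle$.  Since $K$ is cyclic, $z$ is admissible.  Note that $z$ is central modulo $C$.

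\medskip
\noindent\emph{Case 1: $[A,z] \not\le S$.}  Then
\[
A_2 = \{ v \in A : (z-1)v \in S \}
\]
is a proper submodule of $A$ containing $S$.  We claim that every $\delta \in \Der(\Gb,A)$ takes its values in $A_2 + [A,G]$.  By freeness, we may subtract a principal derivation and assume that $\delta(z) = 0$.  By Lemma~\ref{centlem}, $\delta(K_0) \le S$, so $\delta(N) \le S$.  Given $g \in \Gb$, write $zg = gy$ in $\Gb$ with $y \in N$.  Then $z\delta(g) = \delta(g) + g\delta(y)$, so $\delta(g) \in A_2$.  This proves the claim.

Choose a maximal submodule of $A$ containing $A_2$.  It has index $p$ and contains $[A,G]$, and it is the kernel of a module homomorphism $\varphi : A \to S$.  By~(\ref{gammaclaim}), some $\beta \in B$ induces $1+\varphi$ on $A$.  For every $\delta \in \Der(\Gb,A)$,
\[
\beta \alpha_\delta \beta^{-1} = \alpha_{(1+\varphi)\delta} = \alpha_\delta.
\]
So $\beta$ centralizes $Y$, and $\beta \notin Y$ because $\varphi \neq 0$.  Thus $E^* = Y$ is not exceptional.  This contradicts Lemma~\ref{freelem}(a).

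\medskip
\noindent\emph{Case 2: $[A,z] \le S$.}  We use Lemma~\ref{freelem}(b).  Since $Y$ is a normal member of $\E(G^*)$, its centralizer is abelian, either because $Y$ is exceptional or by Lemma~\ref{tightlem}(a).  So $\Inn(G)$ is abelian and $G$ has class $2$.  As $d(G) = 2$, the group $G'$ is cyclic.  It contains $[A,z] = S$, so $r = 1$, $a = 2$, and $|G:C| = 2$.

Now $G = \langle z,y \rangle$ for some $y \in C$, and $[z,y]^2 = [z^2,y] = 1$ because $C$ is abelian.  Hence $|G'| = 2$.  By Proposition~\ref{facts}(d), $A \le R \le \Phi(G) \le Z(G)$, contradicting $A \neq S$.
\end{proof}

\begin{prop} \label{nonnormalprop}
If $E$ is not normal in $G$, then $G$ grows.
\end{prop}

\begin{proof}
By Lemma~\ref{tightlem}(b), $C/A$ is non-cyclic and $|E : E \cap R| = p$.  Let $V = C/\Phi(C)A$.  Then $\dim V \ge 2$, and the image of $R$ in $V$ is $[V,G]$, which has codimension $1$.  So $[V,G]$ is the only maximal submodule of $V$, and any vector outside it generates $V$.  It follows that
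\begin{equation} \label{generate}
\textrm{for every $u \in C \setminus R$, the conjugates of $uA$ generate $C/A$.}
\end{equation}
This has two consequences.  First, since $C/A$ is non-cyclic,
\begin{equation} \label{centerbound}
Z(\Gb) \cap (C/A) \le R/A.
\end{equation}
Second, taking $u \in E \setminus R$ shows that $C/[C,G]A$ has order $p$, so $R = [C,G]A$.

Choose a normal subgroup $R_1$ of $G$ with $\Phi(C)A \le R_1 < R$ and $|R:R_1| = p$.  Then $G$ acts non-trivially on the two-dimensional space $C/R_1$.  The kernel $M$ of this action has index $p$ and contains $C$.  An element $g \in G \setminus M$ has fixed space $R/R_1$, so
\begin{equation} \label{powers}
\textrm{if $g \in G \setminus M$, then every power of $g$ that lies in $C$ lies in $R$.}
\end{equation}
Fix such a $g$, and let $z$ be a power of $g$ whose image in $G/R$ has order $p$.  By~(\ref{powers}), $z$ is admissible.

\medskip
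\noindent\emph{Case 1: $[A,z] \le S$.}  By Lemma~\ref{freelem}(b), $p = 2$, $d(G) = 2$, and $C$ contains all squares.  By~(\ref{powers}), the square of every element of $G \setminus M$ lies in $R \le G'A$.  These elements generate $G$, so $G/G'A$ is elementary abelian, necessarily of order $4$.  The group $\Gb$ is non-abelian by~(\ref{centerbound}), so $|Z(\Gb)| = 2$ by Proposition~\ref{facts}(c).  Also $\chi(\Gb,A) \ge 1$ by Corollary~\ref{kercor}(a).  Hence $G$ grows by Lemma~\ref{growlem}.

\medskip
\noindent\emph{Case 2: $[A,z] \not\le S$.}  Consider the normal subgroup
\[
D = \iota^{-1}(Y) = \{ x \in C_G(R) : [x,G] \le A \}.
\]
It contains $A$, and it lies in $R$ by~(\ref{centerbound}).  So $D \le Z(R)$.  Also $D \cap E = A$, because $A$ is the core of $E$.

We claim that every $x \in D$ with $x^p = 1$ lies in $A$.  If not, then $x \notin E$, and $(E \cap R)\langle x \rangle$ is a member of $\E(G)$.  Its core contains the normal subgroup $A\langle x \rangle$, whereas every member of $\E(G)$ has core $A$.  This proves the claim.

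Since $E \neq A$, we have $E^* \neq Y$.  So in both alternatives of Lemma~\ref{freelem}(a), the core of $E^*$ properly contains $Y$.  As $G^*$ is a $p$-group, there is an element $u \in E \setminus A$ such that $\iota(u)$ is central in $G^*$ modulo $Y$.  Then $[u,G] \le D$.

Suppose that $u \in R$.  Each conjugate of $u$ has the form $xu$ with $x \in D$.  Since $x$ commutes with $u$, we have $x^p = 1$, and so $x \in A$.  Then $A\langle u \rangle$ is a normal subgroup of $G$ lying in $E$, which is impossible.  So $u \notin R$.

The subgroup $D\langle u \rangle$ is normal in $G$, so it equals $C$ by~(\ref{generate}).  Since $u^p = 1$ and $D \le R$, we get $D = R$.  Thus $R/A$ is central in $\Gb$ and $C/A$ is abelian.  By~(\ref{generate}) again, $C/A$ is generated by elements of order $p$, so it is elementary abelian.

Let $|R:A| = p^s$, and choose hyperplanes $N_1/A, \dots, N_s/A$ of $R/A$ with trivial intersection.  Each $N_i$ is normal in $G$, and $C/N_i$ is non-cyclic.  By Corollary~\ref{kercor}(a),
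\[
\chi(G/N_i,A) \ge 1 > \chi(G/R,A).
\]
So there is a derivation $\delta_i \in \Der(\Gb,A)$ whose restriction to $R/A$ is a homomorphism with kernel exactly $N_i/A$.  These $s$ restrictions are linearly independent.  The derivations that vanish on $R/A$ form a space of dimension $a$, so $\chi(\Gb,A) \ge s$.  By~(\ref{centerbound}) and Lemma~\ref{growlem}(b), $G$ grows.
\end{proof}

\begin{thmx}[Theorem~\ref{orderthm}]
Suppose that $G$ and $\Aut(G)$ are both tight $p$-groups.  Then $G$ grows or $G \cong D_8$.
\end{thmx}

\begin{proof}
If (1) of Theorem~\ref{tightthm} holds, use Proposition~\ref{cyclicprop}.  If (1) fails and (2) holds, use Proposition~\ref{exceptprop}.  If both fail, use Proposition~\ref{normalprop} or Proposition~\ref{nonnormalprop}.
\end{proof}

\section{Summary}
\label{summarysec}

To deduce Theorem~\ref{mainthm} from Theorems~\ref{rankthm} and~\ref{orderthm}, we need two elementary lemmas.  The first covers abelian groups.

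\begin{lem} \label{abelianlem}
Let $G$ be a non-trivial abelian $p$-group such that $\Aut(G)$ is a $p$-group.  Then either $m(\Aut(G)) > m(G)$, or $G$ is one of $\Z_2$, $\Z_4$, and $\Z_4 \times \Z_2$.
\end{lem}

\begin{proof}
Inversion is an automorphism, so $p = 2$.  There is no direct factor $\Z_2 \times \Z_2$, as this would give an automorphism of order $3$.  Let $S_0 = S \cap \Phi(G)$.  The group $Y(S_0,S_0)$ has dimension $m(G) \dim S_0$, so we may assume that $\dim S_0 \le 1$.  Then $G$ is $\Z_2$, or it is $\Z_{2^k}$ or $\Z_{2^k} \times \Z_2$ with $k \ge 2$.  If $k \ge 3$, then $Y(S_0,S_0)$ has dimension $m(G)$, and inversion is a central involution of $\Aut(G)$ lying outside it.
\end{proof}

The second lemma is known (see Ying~\cite{yin}), but the proof is short enough to include.

\begin{lem} \label{yinglem}
If $P$ is a non-cyclic $p$-group and $\Aut(P)$ is nilpotent, then $\Aut(P)$ is a $p$-group.
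\end{lem}

\begin{proof}
Suppose that $\alpha \neq 1$ is an automorphism of order prime to $p$.  It commutes with every automorphism of $p$-power order.  By~(\ref{commute}), $[P,\alpha] \le Z(P)$, so coprime action gives $P = C_P(\alpha) \times [P,\alpha]$.

Whenever $P = P_1 \times P_2$ with $P_2$ abelian, a homomorphism $\lambda : P_1 \to P_2$ gives an automorphism $\tau_\lambda : (x,y) \mapsto (x,\lambda(x)y)$ of $p$-power order.  If $C_P(\alpha) \neq 1$, then there is a non-trivial $\lambda : C_P(\alpha) \to [P,\alpha]$, and $\tau_\lambda$ does not commute with $\alpha$.  So $P$ is abelian, and $C_P(\alpha) = 1$ for every choice of $\alpha$.

Write $P = P_1 \times P_2$ with both factors non-trivial.  If $p$ is odd, then inverting $P_1$ and fixing $P_2$ is a choice of $\alpha$ with $C_P(\alpha) \neq 1$.  If $p = 2$, take $\lambda$ with image of order $2$.  Then $\alpha$ normalizes the subgroup $[P,\tau_\lambda]$ of order $2$, so again $C_P(\alpha) \neq 1$.  Both cases are contradictory.
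\end{proof}

\begin{thmx}[Theorem~\ref{mainthm}]
Let $G$ be a finite nilpotent group, and suppose that $\Aut^n(G) \cong G$ for some $n \ge 1$.  Then $G$ is trivial or $G \cong D_8$.  In particular, $D_8$ is the only non-trivial finite $p$-group isomorphic to its automorphism group.
\end{thmx}

\begin{proof}
Put $G_j = \Aut^j(G)$.  Up to isomorphism, this sequence is periodic.  If some $G_j$ is trivial or $D_8$, then so is every later term, and hence so is $G$.  Assume for a contradiction that this does not happen.

Suppose first that every $G_j$ is a $p$-group for a single prime $p$.  No $G_j$ is $\Z_2$, $\Z_4$, or $\Z_4 \times \Z_2$, since the towers of these groups reach $1$ or $D_8$.  By Theorem~\ref{rankthm} and Lemma~\ref{abelianlem}, the sequence $m(G_j)$ is non-decreasing.  Being periodic, it is constant.  By Lemma~\ref{abelianlem}, no $G_j$ is abelian, so every $G_j$ is tight.  By Theorem~\ref{orderthm}, the pairs $(|G_j|, r(G_j))$ are strictly increasing in lexicographic order.  This contradicts periodicity, and proves the theorem for towers of $p$-groups.

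Now consider the general case.  If $\Aut(H)$ is nilpotent, then so is $H/Z(H)$, and hence so is $H$.  Working backward from $G_n \cong G$, we see that every $G_j$ is nilpotent.  Thus $G_{j+1}$ is the direct product of the automorphism groups of the Sylow subgroups of $G_j$.  Let $p$ be the largest prime dividing some $|G_j|$.  By the previous paragraph, $p$ is odd.

Let $P_j$ be the Sylow $p$-subgroup of $G_j$.  If $Q$ is a Sylow $q$-subgroup of $G_j$ with $q < p$, then by Lemma~\ref{yinglem} either $Q$ is cyclic or $\Aut(Q)$ is a $q$-group.  In both cases, $p$ does not divide $|\Aut(Q)|$.  So $P_{j+1}$ is isomorphic to the Sylow $p$-subgroup of $\Aut(P_j)$.

If some $P_j$ is cyclic, then the later terms are cyclic and shrink to the trivial group.  By periodicity they are all trivial, contrary to the choice of $p$.  So no $P_j$ is cyclic, and Lemma~\ref{yinglem} gives $P_{j+1} \cong \Aut(P_j)$ for all $j$.  This is a periodic tower of non-trivial $p$-groups with $p$ odd, which we have already excluded.
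\end{proof}

\begin{cor}
No nilpotent group other than the trivial group and $D_8$ occurs twice in the automorphism tower of a finite group.  In particular, if every $\Aut^n(G)$ is nilpotent, then either the tower reaches the trivial group or $D_8$, or
\[
\lim_{n \to \infty} |\Aut^n(G)| = \infty.
\]
\end{cor}

\begin{proof}
The first claim is Theorem~\ref{mainthm} applied to the repeated term.  The second follows because there are only finitely many groups of each order.
\end{proof}

Outside the nilpotent groups there are many fixed points, including all complete groups.  Our method does not reach this setting, because Lemma~\ref{schreier} needs the acting group to be a $p$-group.  We therefore end with a question.

\begin{question}
Let $G$ be a finite group with $\Aut^n(G) \cong G$ for some $n \ge 1$.  Must $\Aut(G)$ be isomorphic to $G$?
\end{question}

\end{document}
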